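\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\D{\mathcal D}\def\U{\mathcal U}\def\E{\mathcal E}\def\M{\mathcal M}
\def\Ct{\mathcal C^{\mathrm{top}}}\def\cs{\mathbin{\#}}

\title{Fibered knots generate a direct summand of the concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each prime fibered knot $K$ that is minimal under homotopy ribbon concordance, we construct a homomorphism on the topological concordance group that counts the copies of $K$ in an arbitrary knot. It follows that fibered knots generate a direct summand of this group. In particular, a connected sum of $\gamma_0$-sharp fibered knots is topologically slice only if it has the form $K\cs-K$, and iterated cables of nontrivial tight fibered knots form a basis of a direct summand of both the smooth and the topological concordance group.
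\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{topologically slice} if it bounds a locally flat disk in $B^4$. The associated concordance group $\Ct$ is a quotient of the smooth concordance group $\mathcal C$. In both groups the inverse of $K$ is its reversed mirror image $-K$.

For fibered knots, being ribbon is much better understood than being slice. Casson and Gordon \cite{CG} proved that the closed monodromy of a fibered ribbon knot extends over a handlebody. Miyazaki \cite{Miy} used this to study ribbon connected sums, and Baker \cite{Bak} applied his work to tight fibered knots. Hom and Park \cite[Theorem 1.1]{HP} then showed that a connected sum of \emph{$\gamma_0$-sharp} fibered knots, those whose genus is detected by the immersed curve $\gamma_0$, is ribbon exactly when it has the form $K\cs-K$. Agol and Ren \cite{AR} recently gave a new treatment of Miyazaki's theorems.

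These results bear on concordance only if one assumes the slice--ribbon conjecture. Unconditional linear independence was obtained for torus knots by Litherland \cite{Lit}, and for certain iterated torus knots in \cite{HKL,CKP}. To show that a family spans a direct summand is harder still, since it requires homomorphisms defined on all knots. We know of no earlier homomorphism $\Ct\to\Z$ that does not factor through Levine's algebraic concordance group \cite{Lev}.

In this article we construct such homomorphisms. Call a fibered knot \emph{minimal} if its monodromy does not compress to that of a fibered knot of smaller genus. Every $\gamma_0$-sharp fibered knot is minimal. Let $\mathcal P$ be the set of nontrivial prime minimal fibered knots. Let $\mathcal B$ be the abelian group with generators $[K]$ for $K\in\mathcal P$ and relations $[K]+[-K]=0$. It is a direct sum of copies of $\Z$ and $\Z/2$.

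\begin{theorem}\label{main}
There is a homomorphism $\nu\colon\Ct\to\mathcal B$ with $\nu(K)=[K]$ for all $K\in\mathcal P$, and the fibered knots generate a direct summand of $\Ct$ that $\nu$ maps isomorphically onto $\mathcal B$.

Moreover, if $J$ is any knot and $\nu(J)=[K_1]+\dots+[K_n]$ with $K_i\neq-K_j$ for $i\neq j$, then $\Delta_{K_1}\cdots\Delta_{K_n}$ divides the Alexander polynomial $\Delta_J$.
\end{theorem}

The theorem of Hom and Park is the special case of the next corollary in which $J$ is the unknot and the concordance is ribbon.

\begin{corollary}\label{sharp}
Let $L$ be a connected sum of $\gamma_0$-sharp fibered knots. Write $L=L_0\cs K\cs-K$, where no two prime summands of $L_0$ are reversed mirror images. Every knot $J$ topologically concordant to $L$ satisfies $\Delta_{L_0}\mid\Delta_J$ and $g(J)\geq g(L_0)$. In particular, $L$ is topologically slice if and only if $L=K\cs-K$.
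\end{corollary}

The next statement strengthens the linear independence that is obtained conditionally in \cite[Corollary 1.2]{HP} and \cite{Bak}. It covers the algebraic knots of Rudolph's question \cite{Rud}, and its second part answers \cite[Question 1.5]{HP} in the negative. Here $K_{p,q}$ is the $(p,q)$-cable of $K$.

\begin{corollary}\label{cables}
The nontrivial prime tight fibered knots, together with the iterated cables of nontrivial tight fibered knots, form a basis of a free direct summand of $\mathcal C$ and of $\Ct$.

If $K$ is a nontrivial tight fibered knot, the same holds for the algebraically slice knots $K_{2,q}\cs-T_{2,q}\cs-K_{2,-1}$, where $q\neq-1$ is odd.
\end{corollary}

We also obtain a case of the primary decomposition problem (see \cite{Cha}).

\begin{corollary}\label{primary}
Let $K$ be fibered and let $J$ be any knot with $\Delta_J$ coprime to $\Delta_K$. If $K\cs J$ is topologically slice, then so are $K$ and $J$.
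\end{corollary}

The proof rests on a rigidity property of slice disks. Let $H_J$ be the rational Alexander module of $J$. For a locally flat slice disk $D$, let $\Lambda_D\subset H_J$ be the kernel of the map to the rational Alexander module of $D$.

\begin{proposition}\label{matching}
Let $K_1,\dots,K_r\in\mathcal P$, and let $D$ be a locally flat slice disk for $K_1\cs\cdots\cs K_r$. Then the indices split into pairs $\{i,j\}$ such that $K_j=-K_i$, and $\Lambda_D$ is the direct sum, over these pairs, of graphs of isomorphisms $H_{K_i}\to H_{K_j}$.
\end{proposition}

To reach non-fibered knots, we glue copies of a slice disk along the edges of a cube until only fibered boundary remains. This extends the doubling of concordances used by Zemke \cite{Zem}.

For the proposition we follow the outline of Casson and Gordon, replacing their loop theorem by a uniformization argument. Duality for noncommutative Alexander modules, as in \cite{COT}, yields a Lagrangian space of Dirichlet functions on a cover of the fiber. The Dirichlet method of Hilbert and Koebe for planar surfaces turns this space into a Kleinian group, and the monodromy extends over its three-manifold. We then analyze the extension in the manner of Bonahon \cite{Bon}.

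We do not prove the slice--ribbon conjecture for fibered knots: our arguments produce disks only in homotopy four-balls. For the same reason, we do not show that $\mathcal P$ spans all fibered knots in $\mathcal C$. The definition of $\nu$ also involves a maximum over all slice disks, which leaves the following open.

\begin{question}
Is $\nu(J)$ computable for an arbitrary knot $J$?
\end{question}

\subsection*{Organization}
Section \ref{back} collects background. In Section \ref{proofmain} we deduce the main theorem and its corollaries from Proposition \ref{matching}. Section \ref{three} builds a three-manifold from a slice disk, and Section \ref{proofprop} proves the proposition.

\section{Background on compressions and division rings}\label{back}

A \emph{compression} of a surface automorphism is an extension over a compression body, taken to be a product near the boundary of the surface. The automorphism \emph{compresses to} the induced map on the interior boundary. We use three known facts.

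\begin{enumerate}
\item[(C1)] If the monodromy of a fibered knot $K$ compresses to a map of a connected surface, that map is the monodromy of a fibered knot in $S^3$. This knot is concordant to $K$ in a homotopy $S^3\times I$ \cite[Lemmas 1.2, 1.3]{Miy}, \cite[Section 2]{AR}, and hence topologically concordant to $K$ \cite{FQ}.
\item[(C2)] Fibered $\gamma_0$-sharp knots are minimal. They include the tight fibered knots and their iterated cables \cite[Remark 2.2, Proposition 2.6, Section 3]{HP}.
\item[(C3)] If $K_1,K_2\in\mathcal P$ and the closed monodromy of $K_1\cs K_2$ extends over a handlebody, then $K_2=-K_1$. This is \cite{CG} with \cite[Theorem 5.5]{Miy}; see also \cite[Theorem 1.13]{AR}.
\end{enumerate}

The prime summands of a minimal knot are minimal, since a compression of a summand extends to the sum. So by (C1), the set $\mathcal P$ spans the subgroup of $\Ct$ generated by fibered knots.

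If an automorphism $h$ permutes finitely many objects, the \emph{return map} on one of them is the least positive power of $h$ preserving it. A finitely generated $\Z[h^{\pm1}]$-module has \emph{type K} if $h-1$ is onto. Equivalently, it is annihilated by some $\Delta\in\Z[t^{\pm1}]$ with $\Delta(1)=1$. The property passes to subquotients and extensions. If $h$ permutes the summands of a direct sum of type K, then each summand has type K for its return map.

\begin{lemma}\label{perm}
If $\Delta(1)=1$, then $\Delta$ vanishes at no root of unity of prime power order. If $h$ permutes a finite set containing $y\neq y'$, then $\Delta(h)(y-y')\neq0$.
\end{lemma}

\begin{proof}
The cyclotomic polynomial of order $p^k$ takes the value $p$ at $1$, which gives the first claim. If $y,y'$ lie in different orbits, sum the coefficients over the orbit of $y$. Otherwise $y'=h^jy$, where the orbit length $w$ does not divide $j$. Evaluate at a root of unity whose order is a prime power dividing $w$ but not $j$.
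\end{proof}

Now let $\Gamma$ be a countable bi-ordered group. Let $\U(\Gamma)$ be the algebra of operators affiliated with its von Neumann algebra, and $\D(\Gamma)$ the division closure of $\C\Gamma$ in it.

A division ring containing $\C\Gamma$ is \emph{Hughes-free} if, for each finitely generated $Q\leq\Gamma$ and each $\chi\colon Q\to\Z$ with $\chi(s)=1$, the powers of $s$ are independent over the division closure of $\C[\ker\chi]$. We use the following.

\begin{enumerate}
\item[(D1)] $\D(\Gamma)$ is a Hughes-free division ring, and rank over it is von Neumann rank. This rank is continuous along sequences of marked groups converging to a finitely generated subgroup of $\Gamma$ \cite[Theorems 1.1, 1.5, Corollary 6.3]{JL}.
\item[(D2)] In any Hughes-free division ring, the division closure of $\C\Gamma$ is $\D(\Gamma)$ \cite{Hug}. This applies to the Malcev--Neumann division rings $\M^+(\Gamma)$ and $\M^-(\Gamma)$ of complex series with well-ordered and reverse well-ordered support.
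\item[(D3)] Given $\chi$ as above, each $b\in\D(Q)$ has a Laurent expansion $\sum b_i$ with $b_i\in\D(\ker\chi)s^i$. There is a well-ordered complexity on $\D(\Gamma)$, unchanged by multiplication by $\Gamma$, with the following property. Every element that is not a scalar multiple of a group element can be written $bg$, with $g\in\Gamma$ and $b\in\D(Q)$ for some $(Q,\chi)$, so that all the $b_i$ have smaller complexity \cite{DHS}; see also \cite[Section 1.4]{JL}.
\end{enumerate}

\begin{lemma}\label{support}
For $H\leq\Gamma$ we have $\D(\Gamma)\cap\U(H)=\D(H)=\D(\Gamma)\cap\M^-(H)$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be $\U$ or $\M^-$, and let $0\neq a\in\D(\Gamma)\cap\mathcal R(H)$. We induct on complexity, the case of a monomial being clear.

Write $a=bg$ as in (D3). By comparing supports, $Qg$ meets $H$; for $\U$, use the Fourier coefficients of $(1+aa^*)^{-1/2}a$. So we may take $g\in H$. Then $b$ lies in the division ring
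\[
D'=\D(Q)\cap\mathcal R(H)=\D(Q)\cap\mathcal R(H\cap Q).
\]
For $u\in S^1$, the automorphism $r_u$ given by $x\mapsto u^{\chi(x)}x$ on $Q$ preserves $D'$.

Write $pb=q$, where $p=\sum p_i\neq0$ and $q=\sum q_j$ are Laurent polynomials with as few homogeneous terms as possible, and some $p_{i_0}=1$. Consider two linear systems in unknowns $x_i,y_j\in\D(Q)$, indexed by the degrees that occur in $p$ and $q$:
\[
\sum_i x_iu^ir_u(b)=\sum_jy_ju^j\quad(u\in S^1),\qquad\qquad
\sum_i x_ib_{j-i}=y_j\quad(j\in\Z).
\]
Laurent expansion shows that they are equivalent. The homogeneous components of a solution of the second system are solutions, and a nonzero one gives a relation $p'b=q'$. By minimality, $(p_i,q_j)$ is the only solution with $x_{i_0}=1$. It therefore lies in every division ring containing the coefficients of either system.

The first system gives $p_i,q_j\in D'$. Hence each $b_l$ lies in $D'$, and so in $\D(H)$ by induction. The second system now gives $p_i,q_j\in\D(H)$, and $b\in\D(H)$.
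\end{proof}

The next construction is a transfinite variant of Harvey's torsion-free derived series \cite{Har}.

\begin{lemma}\label{quotient}
Every countable group $G$ has a characteristic subgroup $N$, with $\Gamma=G/N$ bi-orderable, such that:
\begin{enumerate}
\item every $G$-equivariant homomorphism from $N$ to $\C$ or to $\D(\Gamma)$ vanishes;
\item the rank over $\D(\Gamma)$ of a matrix over $\C\Gamma$ is at least the rank of its augmentation.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $N=G$. Given $N$, let $N'$ be the common kernel of the homomorphisms in (1). At limit ordinals take intersections. The process stops at a countable stage, where (1) holds.

The abelian group $A=N/N'$ embeds in a product of copies of $\C$ and $\M^+(\Gamma)$. These have $\Gamma$-invariant orders as additive groups, so $\Gamma'=G/N'$ is bi-orderable. At limit stages bi-orderability persists, and so does (2), by (D1). It remains to show that rank does not drop from $\Gamma$ to $\Gamma'$.

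Order of vanishing along the augmentation ideal is a $\Gamma'$-invariant discrete valuation $v$ on the fraction field of $\C A$. Consider series $\sum_{g\in\Gamma}x_g\tilde g$, with coefficients in the completion of this field and $\tilde g\in\Gamma'$ a lift of $g$. Require that $\{g:v(x_g)<j\}$ be well-ordered for all $j$ and empty for $j\ll0$. These series form a complete discretely valued ring $\mathcal F\supset\C\Gamma'$. Its residue ring is a Malcev--Neumann division ring containing $\M^+(\Gamma)$. Thus $\mathcal F$ is a division ring, and a square matrix over $\C\Gamma'$ that is invertible over $\D(\Gamma)$ is invertible over $\mathcal F$.

By (D2), it suffices to check that $\mathcal F$ is Hughes-free. For $Q\leq\Gamma'$, the same construction gives a division subring $\mathcal F_Q$. The derivation $x\mapsto\chi(x)x$ of $\C Q$ lowers $v$ by at most one, so it extends termwise to $\mathcal F_Q$. It kills the division closure of $\C[\ker\chi]$, and the powers of $s$ are eigenvectors with distinct eigenvalues. So they are independent.
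\end{proof}

\section{Proof of the main theorem}\label{proofmain}

In this section we assume Proposition \ref{matching}. The space $H_J$ carries Milnor's symplectic form \cite{Mil}, and each $\Lambda_D$ is a Lagrangian submodule. We identify $H_{-J}$ with $H_J$, carrying the opposite form, so that the standard disk for $J\cs-J$ gives the diagonal.

A Lagrangian in $H_{J_1}\oplus\dots\oplus H_{J_r}$ is \emph{realized} if it equals $\Lambda_D$ for a slice disk $D$ of $J_1\cs\cdots\cs J_r$. We call the $J_i$ its \emph{slots}. Rotating one summand about its axis multiplies its coordinate by $t$, so choices of base points do not matter.

Realized Lagrangians are closed under reordering and merging slots, direct sums, and mirror images. They are also closed under \emph{gluing}: if $\Lambda\subset H_A\oplus H_J\oplus H_{-J}$ is realized, then so is
\[
\{a\in H_A:(a,x,x)\in\Lambda\text{ for some }x\}.
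\]
To see this, attach the standard concordance from $A$ to $A\cs J\cs-J$. The new kernel contains the displayed subspace, and both are Lagrangian. To \emph{double} $\Lambda$ along some slots is to glue it to its mirror image along them.

\begin{lemma}\label{cube}
Let $K\in\mathcal P$, let $J_1,\dots,J_m$ be any knots, and let $\Lambda\subset H_K\oplus\bigoplus H_{J_i}$ be realized. Then $\Lambda\cap(H_K\oplus H_{J_i})$ projects onto $H_K$ for some $i$.
\end{lemma}

\begin{proof}
Place $\Lambda$ at the even vertices of $\{0,1\}^m$ and its mirror image at the odd ones. Along each edge in direction $i$, glue the slots $J_i$ and $-J_i$. The result is realized and all its slots are $\pm K$. Proposition \ref{matching} pairs the origin with another vertex $v$. Choose $i$ with $v_i=1$.

Let $\lambda\in\Lambda$ have zero $J_i$-coordinate, and let $x$ be its $K$-coordinate. Put $\lambda$ at every vertex whose $i$th coordinate is $0$, and put $0$ at the others. This is compatible with every gluing. It gives an element equal to $x$ at the origin and to $0$ at $v$, so $x=0$. Hence $H_K$ lies in $(\Lambda\cap H_{J_i}^\perp)^\perp=\Lambda+H_{J_i}$.
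\end{proof}

For each knot $J$, choose $I_J=\Lambda\cap H_J$ of maximal dimension among all realized $\Lambda$ having $J$ as a slot. Take $I_{-J}=I_J$, and put $\bar H_J=I_J^\perp/I_J$. Doubling along the other slots realizes
\[
\{(x,x'):x\in I_J^\perp,\ x-x'\in I_J\}\subset H_J\oplus H_{-J}.
\]
In particular $I_K=0$ for $K\in\mathcal P$, by Proposition \ref{matching}.

Gluing this relation onto each slot turns a realized Lagrangian into a realized one containing $\bigoplus I_{J_i}$. We call the latter \emph{reduced} and view it in $\bigoplus\bar H_{J_i}$. Reduced Lagrangians are closed under gluing and mirror images. By maximality, a reduced Lagrangian meets each $\bar H_{J_i}$ trivially.

For $K\in\mathcal P$, a \emph{copy of $K$ in $J$} is the image $U$ of a map $H_K\to\bar H_J$ whose graph lies in some reduced Lagrangian with slots $-K,J,\dots$. The map is necessarily an isometric embedding of modules.

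Merge the remaining slots into one knot $-A$ and reduce again. The Lagrangian then splits as the graph above plus a Lagrangian in $U^\perp\oplus\bar H_{-A}$ meeting both summands trivially. So it is the graph of an isomorphism
\begin{equation}\label{split}
\bar H_J\cong H_K\oplus\bar H_A
\end{equation}
that takes $U$ to $H_K$.

\begin{lemma}\label{copies}
\begin{enumerate}
\item Let $\Lambda\subset\bigoplus\bar H_{J_i}$ be reduced, and let $U$ be a copy of $K$ in $J_1$. Then $\Lambda$ contains the graph of an isomorphism from $U$ to a copy of $-K$ in another slot.
\item Let $U$ and $U'$ be copies of $K$ and $K'$ in $J$. Then either $U\perp U'$, or $U=U'$ and $K=K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Gluing on the mirror image of \eqref{split} rewrites $\Lambda$ as a reduced Lagrangian with the slot $J_1$ replaced by two slots $K$ and $A$. Apply Lemma \ref{cube}. The slot it provides is not $A$, since $\Lambda\cap\bar H_{J_1}=0$. So we obtain the graph of a map from $U$ to some $\bar H_{J_i}$ with $i\neq1$. Its image is a copy of $-K$ by definition.

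(2) Apply (1) to $U$ and the Lagrangian \eqref{split} for $U'$. This gives $U\subset U'$ or $U\perp U'$. By symmetry, $U=U'$ in the first case. In that case the Lagrangian constructed in (1) has slots $K$ and $-K'$, and it contains the graph of an isomorphism between them. Double it along its other slots. Proposition \ref{matching} must pair these two slots, so $K=K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{copies}(2), a knot $J$ contains finitely many copies of knots in $\mathcal P$. They are mutually orthogonal, and each has a well-defined knot type. Let $\nu(J)$ be the sum of their types in $\mathcal B$. Then $\nu(-J)=-\nu(J)$, and the diagonal shows that $\nu(K)=[K]$ for $K\in\mathcal P$.

Suppose that $J_1\cs\cdots\cs J_r$ is slice, and choose a reduced Lagrangian $\Lambda$. Lemma \ref{copies}(1) gives each copy $U$ a partner of the opposite type in another slot. The partner is unique: two different partners would be orthogonal, and the two graphs in $\Lambda$ would then pair by the nondegenerate form on $U$.

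Thus the copies cancel in pairs, and $\sum\nu(J_i)=0$. The cases $r=2,3$ show that $\nu$ is a homomorphism on $\Ct$. It is left inverse to the natural map $\mathcal B\to\Ct$, whose image is the subgroup generated by fibered knots.

Finally, the direct sum of all copies in $J$ is a subquotient of $H_J$. After cancelling opposite pairs, their types are $K_1,\dots,K_n$. This gives the divisibility.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
By (C2), the prime summands of $L_0$ lie in $\mathcal P$. Since $\nu(J)=\nu(L_0)$, we have $\Delta_{L_0}\mid\Delta_J$. Hence $2g(L_0)=\deg\Delta_{L_0}\leq2g(J)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cables}]
The map $\mathcal B\to\Ct$ factors through $\mathcal C$, so $\mathcal B$ is a summand of both groups. Cables are prime, so the first family lies in $\mathcal P$. Its members all have $\varepsilon=1$, while their reversed mirror images have $\varepsilon=-1$ \cite[proof of Corollary 1.2]{HP}. They therefore generate distinct $\Z$ factors of $\mathcal B$.

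The second family is algebraically slice by \cite{LM}. The coefficients of the $[K_{2,q}]$ in $\nu$, for $q\neq-1$, form a dual basis to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primary}]
Since $\nu(K)=-\nu(J)$, the Alexander polynomial of any knot occurring in $\nu(K)$ divides both $\Delta_K$ and $\Delta_J$. So $\nu(K)=0$. Then $K$ is slice, and hence so is $J$.
\end{proof}

\section{From slice disks to three-manifolds}\label{three}

Let $\phi$ be an orientation-preserving automorphism of a closed connected surface $F$, with $H_1(F;\Z)$ of type K. A \emph{filling} of $\phi$ consists of:
\begin{itemize}
\item a compact connected oriented irreducible three-manifold $V$, with $\pi_1V$ isomorphic to a Kleinian group and $\partial V=F\sqcup P$, where $P$ is a union of incompressible tori;
\item an extension $h$ of $\phi$ over $V$;
\item an $h$-invariant choice of slopes on $P$, whose Dehn filling $V^\bullet$ has $H_1(V^\bullet;\Z)$ of type K.
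\end{itemize}
Put $\Lambda(V)=\ker(H_1(F;\Q)\to H_1(V^\bullet;\Q))$. An invariant line in the rational homology of a torus has eigenvalue $\pm1$. So $F$ is not a torus if it has a filling, or if it is the closed fiber of a slice knot.

\begin{proposition}\label{filling}
Let $D$ be a locally flat slice disk for a nontrivial fibered knot. Then the closed monodromy $(F,\phi)$ has a filling $V$ with $\Lambda(V)=\Lambda_D$.
\end{proposition}

Let $W$ be the exterior of $D$. It is a homology circle with the homotopy type of a finite complex, and its boundary $M$ is the mapping torus of $\phi$. Let $\widetilde W$ be its infinite cyclic cover.

Apply Lemma \ref{quotient} to $G=\pi_1\widetilde W$. Write $\D$, $\U$ and $\M^\pm$ for the rings attached to $\Gamma$. Conjugation by a meridian gives an automorphism $\theta$ of $\Gamma$ compatible with $\phi$. Let $B$ be a countable $K(\Gamma,1)$ containing $F$.

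\begin{lemma}\label{data}
\begin{enumerate}
\item The image of $H^1(B;\D)\to H^1(F;\D)$ has half the dimension of the target. The kernel of $H_1(F;\Q)\to H_1(B;\Q)$ is $\Lambda_D$.
\item There is a symmetric $\Delta$ with $\Delta(1)=1$ such that $\Delta(\theta)$ annihilates $H^2(B;\Z)$ and $H_2(B;\Q)$.
\item There is $\mu\in H_3(B,F;\Q)$ with $\partial\mu=[F]$ such that $\cap\mu\colon H^2(B;\Q)\to H_1(B,F;\Q)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{quotient}(1) and the five-term sequence, $H^1(B)\to H^1(\widetilde W)$ is bijective and $H^2(B)\to H^2(\widetilde W)$ is injective, with coefficients in $\Z$, $\Q$ or $\D$. The modules $H_1(\widetilde W;\Z)$ and $H_2(\widetilde W;\Z)$ have type K, which gives (2). Milnor duality for $\widetilde W$ \cite{Mil} gives (3). It remains to prove the first claim of (1).

Let $R=\D[t^{\pm1};\theta]$, a principal ideal domain. The rank of a matrix over the fraction field of $R$ is the limit of the normalized $\D$-ranks of its truncations to finitely many powers of $t$. The same holds over $\C[t^{\pm1}]$. Since $W$ is acyclic over $\C(t)$, Lemma \ref{quotient}(2) shows that $H_*(W;R)$ is torsion, and so finite-dimensional over $\D$.

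Duality and universal coefficients now give $\dim H_i(W,M;R)=\dim H_{3-i}(W;R)$. Also $H_*(M;R)=H_*(F;\D)$. So the dimensions in the exact sequence of $(W,M)$ are symmetric about the term $H_1(M;R)$. Hence $H_1(F;\D)\to H_1(\widetilde W;\D)$ has kernel and image of equal dimension.
\end{proof}

\subsection*{Uniformization}
Let $\Omega$ be the preimage of $F$ in the universal cover $\widetilde B$, with base component $\Omega_0$. Let $\M$ be a module of series on $\Gamma$, such as $\ell^2\Gamma$ or $\M^\pm$. An $\M$-valued cochain on $B$ is the same as a scalar cochain $c$ on $\widetilde B$ with $\sum_gc(g^{-1}\sigma)g\in\M$ for each simplex $\sigma$.

Call a function $f$ on an invariant subset of $\widetilde B$ \emph{$\M$-admissible} if
\[
\sum_g\big(f(g^{-1}x)-f(g^{-1}y)\big)g\in\M\qquad\text{for all }x,y.
\]
Such functions extend admissibly to $\widetilde B$. Their coboundaries are exactly the $\M$-valued $1$-cocycles of $B$.

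Triangulate $F$ with $n$ edges, and lift each edge to $\Omega_0$. Let $Z(\M)\subset\M^n$ consist of the restrictions to $F$ of $1$-cocycles of $B$. If $\M$ is a $\D$-module, then $Z(\M)$ is the annihilator of the $\D$-cycles of $F$ that bound in $B$. So the edges can be divided into a \emph{first} and a \emph{second kind} such that
\[
Z(\M)=\{(x,mx)\},
\]
where $m$ is a matrix over $\D$ that does not depend on $\M$.

The closure $\mathcal Z$ of $Z(\ell^2\Gamma)$ is the graph of the closed operator $m$. Indeed, the countably many values of a $\U$-cocycle all become bounded after right multiplication by projections increasing to $1$.

Let $\Gamma_1$ be generated by the image of $\pi_1F$ and the supports in $\M^-$ of the entries of $m$. By Lemma \ref{support}, these entries lie in $\D(\Gamma_1)$. They therefore lie in $\D(Q)$ for a finitely generated $Q\leq\Gamma_1$, so $\Gamma_1$ is finitely generated. Put $\Omega_1=\Gamma_1\Omega_0$.

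Fix a conformal structure on $F$. Averaging local primitives over small disks about the vertices gives a bounded map $\mathsf R$ from closed $L^2$ one-forms on $\Omega$ to $\ell^2$-cocycles. It induces the de Rham isomorphism on reduced cohomology \cite[Chapter 1]{Luc}. Let $\E=\mathsf R^{-1}\mathcal Z$.

\begin{lemma}\label{unif}
There is a conformal embedding $z$ of $\Omega_1$ onto a set of full measure in $S^2$ that conjugates $\Gamma_1$ to a Kleinian group. For $U\in C^\infty(S^2)$, the form $z^*dU$, extended by zero, lies in $\E$. Moreover $\theta(\Gamma_1)=\Gamma_1$.
\end{lemma}

\begin{proof}
Since $[F]=0$ in $H_2(B;\Q)$, we have $\int\omega\wedge\omega'=0$ on $\E$. The space $\E$ contains $dC_c^\infty$, and by Lemma \ref{data}(1) it has half the von Neumann dimension in reduced cohomology. Therefore
\begin{equation}\label{hodge}
\E^\perp=*\E.
\end{equation}

Let $\mathcal A$ consist of the functions with $L^2$ differential whose averages form an $\ell^2$-admissible function. Then $d\mathcal A$ is dense in $\E$. By the Poincar\'e inequality, $\mathcal A$ is closed under composition with Lipschitz maps $\C\to\C$.

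\emph{A meromorphic function.} Take a coordinate $\zeta$ centered at a point of $\Omega_0$, and a cutoff $\eta$ equal to $1$ near that point. Write $-\bar\partial\eta/\zeta=\omega_1+*\omega_2$ with $\omega_i\in\E$. Then $\omega=\omega_1+i\omega_2\in\E$ has $(0,1)$-part $-\bar\partial\eta/\zeta$.

Choose $u_k\in\mathcal A$ with $du_k\to\omega$. Add constants and pass to a subsequence, so that on each component $u_k$ either converges locally or tends to $\infty$, and so that it converges on $\Omega_0$. After a compactly supported change, $u_k$ is independent of $k$ on the support of $\eta$. The limit $z$ of $z_k=\eta/\zeta+u_k$ is a holomorphic map $\Omega\to S^2$.

For $U\in C^\infty(S^2)$ we have $U\circ z_k\in\mathcal A$. The Euclidean gradient of $U$ is bounded and vanishes at $\infty$, so dominated convergence gives $z^*dU\in\E$.

\emph{Injectivity.} Let $\Omega'$ be the union of the components on which $z$ is nonconstant. Let $N(w)$ count the preimages of $w$ in $\Omega'$. This function is integrable on $S^2$, and $\int N\,dU\wedge dU'=0$ for all $U,U'$. So $N$ is constant almost everywhere.

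On $\Omega'$ the function $z$ has one simple pole, and it has finite Euclidean area away from that pole. Hence $N=1$ almost everywhere. Being open, $z$ embeds $\Omega'$ onto a set of full measure.

\emph{The group.} By \eqref{hodge} and the Hodge decomposition of $S^2$, the orthogonal projection $\Pi$ onto $\E$ preserves forms supported in $\Omega'$. There it agrees with the projection onto exact forms on $S^2$. Off the diagonal, its component from $(0,1)$-forms to $(1,0)$-forms has kernel a nonzero constant times
\begin{equation}\label{kernel}
\frac{dz(x)\,dz(y)}{(z(x)-z(y))^2}.
\end{equation}
This kernel vanishes nowhere. So $\Omega'$ is a minimal nonempty union of components whose indicator function preserves $\E$. Its translates are thus equal or disjoint, and $\Omega'=H\Omega_0$ for its stabilizer $H$. The lift of $\phi$ preserves $\E$ and $\Omega_0$, so $\theta(H)=H$.

The projection onto $\mathcal Z$ commutes with the projection onto $\ell^2(H)^n$. Its entries therefore lie in the von Neumann algebra of $H$, and those of $m$ lie in $\U(H)$. Lemma \ref{support} gives $\Gamma_1\leq H$. Conversely, the indicator of $\Omega_1$ preserves $\E$, since $m$ is defined over $\D(\Gamma_1)$. Thus $H=\Gamma_1$.

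Finally, let $g\in\Gamma_1$. Then $z\circ g$ gives the same kernel \eqref{kernel}. Compose it with a M\"obius map to obtain $w$ with the same pole and residue as $z$. Taking $y$ to be the pole gives $dw=dz$. Then $(w(x)-w(y))^2=(z(x)-z(y))^2$, so $w-z$ is the same constant on every component. Hence $\Gamma_1$ acts by M\"obius maps. It is discrete because it acts freely and properly on $\Omega_1$.
\end{proof}

We regard $\Omega_1$ as a subset of $S^2$. The manifold $(\mathbb H^3\cup\Omega_1)/\Gamma_1$ has boundary $F$. It has a compact irreducible core $V$ containing $F$ \cite{McC}.

\begin{lemma}\label{tori}
Every component of $P=\partial V\smallsetminus F$ is a torus.
\end{lemma}

\begin{proof}
Let $(V',F')$ be a finite cover of $(V,F)$, and let $\Sigma\subset V'$ be a connected oriented properly embedded surface. We claim that $[\partial\Sigma\cap F']\in H_1(V';\Q)$ lies in the span of the parabolic elements.

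Let $\widetilde\Sigma$ be a component of its preimage in the universal cover, and let $C$ be its stabilizer in $\pi_1V'$. Let $\beta$ be the indicator of one side of $\widetilde\Sigma$. Restricting to $\Omega_1$, we view $\beta$ as a measurable function on $S^2$.

Write $m=m_1m_2^{-1}m_3$ with each $m_i$ a matrix over $\C\Gamma_1$. The part $\mathcal Z_1$ of $\mathcal Z$ supported on $\Omega_1$ is then the closure of a coordinate projection of the $\ell^2$-solutions of a finite linear system over $\C\Gamma_1$.

Place the scalar unknowns equivariantly in the universal cover of $V$. Only finitely many $C$-orbits of equations involve both sides of $\widetilde\Sigma$. A solution that vanishes on all unknowns of those equations remains a solution after multiplication by $\beta$. Hence
\[
\mathcal Z'=\{c\in\mathcal Z_1:\beta c\in\mathcal Z_1\}
\]
has finite von Neumann codimension $d$ over $C$. (This counting goes back to Linnell \cite{Lin}.)

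Let $\Omega(C)$ be the domain of discontinuity of $C$. Suppose that $\beta$ is not almost everywhere constant near some point of $\Omega(C)\smallsetminus\Omega_1$. Such points are not isolated. So we can choose $d+1$ small disks about such points, with all their $C$-translates disjoint, that avoid the stars meeting $\partial\widetilde\Sigma$. In the $j$th disk choose test functions $U_j,U_j'$ with $\int\beta\,dU_j\wedge dU_j'\neq0$.

Let $\omega$ be an $\ell^2$-combination of the $C$-translates of the $dU_j$. If $\mathsf R\omega\in\mathcal Z'$, then $\beta\omega\in\E$, and pairing with the translates of the $dU_j'$ gives $\omega=0$. So $\ell^2(C)^{d+1}$ injects into $\mathcal Z_1/\mathcal Z'$, a contradiction.

Thus $\{\beta=1\}$ defines a subsurface of $\Omega(C)/C$ with boundary $\partial\Sigma\cap F'$. By Ahlfors' finiteness theorem \cite{Ahl}, this subsurface has finite type and its punctures are parabolic. The claim follows.

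By the claim, the rank of the form $\int_{F'}a\cup b$ on $H^1(V';\Q)$ is at most the dimension of the span of the parabolics. The group $\Gamma_1$ has finitely many conjugacy classes of maximal parabolic subgroups \cite{Sul}. So along a residual chain of finite regular covers, this rank divided by the degree tends to zero.

The rank of a form $b$ on $\ker\delta$ equals $\operatorname{rk}\left(\begin{smallmatrix}b&\delta^*\\ \delta&0\end{smallmatrix}\right)-2\operatorname{rk}\delta$. By (D1), therefore, $\int_{\Omega_1}c\cup c'=0$ for \emph{all} $\ell^2$-cocycles $c,c'$ on the universal cover of $V$.

By Thurston's hyperbolization theorem \cite{Mor}, $V$ has a second, geometrically finite, Kleinian structure whose conformal boundary consists of all non-torus boundary components. Smooth functions on $S^2$ are $\ell^2$-admissible on its domain of discontinuity, because in the chordal metric
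\[
|gx-gy|^2=|g'(x)|\,|g'(y)|\,|x-y|^2\qquad\text{and}\qquad\sum_g|g'(x)|^2<\infty.
\]
So every $dU\wedge dU'$ integrates to zero over the preimage of $F$. That preimage must have full measure, and there is no other non-torus component.
\end{proof}

The tori in $P$ are incompressible, and they correspond to the conjugacy classes of maximal $\Z^2$ subgroups of $\Gamma_1$. So $\theta$ is induced by a homotopy equivalence of $V$ that equals $\phi$ on $F$ and is a homeomorphism on $P$. By Waldhausen's theorem \cite[Theorem 13.6]{Hem}, we may take it to be a homeomorphism $h$. Enlarge $B$ to contain $V$, and extend $h$ to a map of $B$ inducing $\theta$.

\subsection*{The slopes}
Let $\mathcal T$ be the space of cocycles in $C^2(B,P;\Q\Gamma)$ that become coboundaries in $C^*(B,P;\D)$. It is $h$-invariant. Write $\bar\alpha$ for the augmentation of $\alpha$.

\begin{lemma}\label{arcs}
For each $x\in H_1(V,F;\Z)$ there is a $\Z\Gamma$-valued $\alpha\in\mathcal T$ such that $\bar\alpha|_V\in H^2(V,P;\Z)$ is dual to $x$. Up to sign, $\bar\alpha\cap\mu$ is the image of $x$ in $H_1(B,F;\Q)$.
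\end{lemma}

\begin{proof}
The preimage $\widehat V$ of $V$ in $\widetilde B$ has simply connected components. So duality identifies $H^2(V,P;\Z\Gamma)$ with
\[
E=H_1(\widehat V,\Omega)=\ker\big(H_0(\Omega)\to H_0(\widehat V)\big),
\]
through restriction to $H^2(F;\Z\Gamma)=H_0(\Omega)$. The group $E$ maps onto $H_1(V,F)$. Likewise $\alpha\cap\mu\in H_1(\widetilde B,\Omega;\Q)$ is determined by $\alpha|_F$. So it suffices to realize generators of the $\Z\Gamma$-module $E$ as restrictions $\alpha|_F$.

Let $Z^-=Z(\M^-)$. Let $Z^+$ be the analogous space over $\M^+$ for the dual cell structure of $F$. Their dimensions add up to $n$, by Lemma \ref{data}(1). A set that is well-ordered in both directions is finite, so the intersection pairing of $Z^+$ with $Z^-$ is a finite sum over the edges of $\Omega$. It vanishes because $F$ bounds in $B$.

For each edge $e$ of $\Omega$ of the first kind, there is $c_e\in Z^-$ equal to $1$ on $e$ and to $0$ on the other edges of that kind. Pairing with these shows that $Z^+$ injects into the coordinates of the second kind. By dimension, this map is onto. So there are analogous elements $c_{e'}\in Z^+$ for the edges $e'$ of the second kind.

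Suppose that $c_e(e')\neq0$. By orthogonality, the supports of $c_e$ and $c_{e'}$ meet exactly in $e$ and $e'$. Each of these cocycles is the coboundary of an admissible function. Replace each function by the indicator of a level set that jumps at $e$. This preserves admissibility and only shrinks supports.

We obtain integral cocycles $c^\pm=\delta f^\pm$ on $\widetilde B$. Their cup product $\alpha=c^+\cup c^-$ has values in $\Z\Gamma$. Up to sign, its restriction to $F$ is the difference of the components of $\Omega$ containing $e$ and $e'$. By the definition of $\Gamma_1$, these differences generate $E$.

For $g\neq1$, the element $g-1$ is a unit in the integral Malcev--Neumann ring. So $P$ is acyclic over that ring, and we may change $c^-$ by an integral coboundary so that it vanishes on $P$. Now $\alpha=\delta(f^+\cup c^-)$ is a coboundary in $C^*(B,P;\M^-)$. Applying a $\D$-linear retraction $\M^-\to\D$ shows that $\alpha\in\mathcal T$.
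\end{proof}

Define an $h$-invariant subspace of $H^1(P;\Q)\cong H_1(P;\Q)$ by
\[
\mathcal L=\{[\xi|_P]:\xi\in C^1(B;\Q),\ \delta\xi=\bar\alpha\text{ for some }\alpha\in\mathcal T\}.
\]

\begin{lemma}\label{slopes}
The space $\mathcal L$ is a direct sum of lines, one in each torus of $P$.
\end{lemma}

\begin{proof}
We use rational coefficients.

\emph{Isotropy.} Let $S$ be a $3$-chain in $B$ with $\partial S$ in $P$. Let $\delta\xi=\bar\alpha$ and $\delta\xi'=\bar\alpha'$, with $\alpha,\alpha'\in\mathcal T$. We show that $(\xi\cup\xi')(\partial S)=0$.

For cochains $x,y$ with values in $\Q\Gamma$, $\D$ or $\Q$, let $\langle x,y\rangle$ be their cup product for the invariant pairing $(a,b)\mapsto a^*b$. Since $\alpha$ and $\alpha'$ vanish on $\partial S$, capping them with $S$, on the front and back faces respectively, gives finite $1$-cycles in $\widetilde B$. These bound finite $2$-chains $Q$ and $Q'$. Whenever $\alpha=\delta x$ and $\alpha'=\delta y$ over $\D$ or over $\Q$, we have
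\[
\langle x,y\rangle(\partial S)=\langle\alpha,y\rangle(S)-\langle x,\alpha'\rangle(S)=\alpha'(Q)-\alpha(Q')^*.
\]
The right side is the image of a fixed element of $\Q\Gamma$. Over $\D$ we may take $x$ and $y$ to vanish on $P$, so that element is zero. Over $\Q$ this is the desired identity.

\emph{Dimension.} Let $P$ have $c$ components. Let $N_1,N_2,N_3$ be the kernels of the maps from $H_1(P)$ to $H_1(B)$, $H_1(B,F)$ and $H_1(V,F)$. The classes extending over $B$ form $N_1^\perp$, and $N_1^\perp\subset\mathcal L\cap N_3$.

Given $x\in N_2$, Lemmas \ref{arcs} and \ref{data}(3) provide $\alpha$ with $\bar\alpha|_V$ dual to $x$ and $\bar\alpha=\delta\xi$. Then $[\xi|_P]\equiv\pm x$ modulo $N_3$. Therefore
\[
\dim\mathcal L\geq\dim N_1^\perp+\dim N_2/N_3=2c+\dim N_2/N_1-\dim N_3.
\]

The Lagrangian $\ker(H_1(\partial V)\to H_1(V))$ projects onto $N_3\subset H_1(P)$ and onto a subspace $N_F\subset H_1(F)$. Hence $\dim N_F-g(F)=\dim N_3-c$. The spaces $N_3$ and $N_F$ have the same image in $H_1(B)$. This image lies in $N_2/N_1$, and it has dimension at least $\dim N_F-g(F)$. It follows that $\dim\mathcal L\geq c$.

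\emph{Splitting.} Since $[P]=-[F]$ vanishes in $B$, the space $\mathcal L$ is Lagrangian. View $H_2(P)$ as the functions on the set of tori. If $r\in H_2(P)$ vanishes in $B$, then isotropy gives $r\mathcal L\subset\mathcal L^\perp=\mathcal L$. By Lemma \ref{data}(2), this applies to every $r\in\Delta(h)H_2(P)$. These functions separate the tori, by Lemma \ref{perm}. So $\mathcal L$ splits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{filling}]
Use the slopes of Lemma \ref{slopes}. Given $x\in H_1(V,F;\Z)$, take $\alpha$ from Lemma \ref{arcs}. By Lemma \ref{data}(2), $\Delta(h)\bar\alpha=\delta\xi$ for an integral cochain $\xi$. So $\Delta(h)x$ is, up to sign, the image of the integral class dual to $[\xi|_P]\in\mathcal L$. Thus $\Delta(h)$ annihilates $H_1(V^\bullet,F;\Z)$, and $H_1(V^\bullet;\Z)$ has type K.

Classes in $H^1(B;\Q)$ restrict into $\mathcal L$, so they vanish on the slopes. Hence $\Lambda(V)\subset\Lambda_D$, and both have dimension $g(F)$.
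\end{proof}

\section{Proof of Proposition \ref{matching}}\label{proofprop}

We cut a filling $V$ of $(F,\phi)$ into simpler ones.

\begin{lemma}\label{cut}
Let $U\subset V$ be an invariant submanifold with incompressible frontier, such that $U\cup F$ is connected. Put $V'=\overline{V\smallsetminus U}$ and $F'=\partial V'\smallsetminus P$. Suppose that $\phi$ compresses to $h|_{F'}$, ignoring spheres. Then each component of $V'$ contains exactly one component of $F'$, and is a filling of its return map.
\end{lemma}

\begin{proof}
The compression exhibits $H_1(F')$ as a subquotient of $H_1(F)$. By excision, $H_1(V'^\bullet,F')$ is a quotient of $H_1(V^\bullet,F)$. So both have type K. Then so does $\ker(H_0(F')\to H_0(V'))$, which therefore vanishes by Lemma \ref{perm}. The remaining conditions are inherited from $V$.
\end{proof}

The lemma applies when $U$ is the characteristic compression body of an invariant subsurface of $F$. That body is unique up to isotopy, so we may assume that $h$ preserves it \cite{Bon}, \cite[Chapter 3]{CM}.

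Now suppose $g(F)\geq2$. Let $\gamma\subset F$ be an invariant essential multicurve, possibly empty, with $F\smallsetminus\gamma$ incompressible in $V$. We apply the characteristic submanifold theorem \cite{JS,Joh}, together with hyperbolization and Mostow rigidity; see \cite{Mor,CM}. After an isotopy, $h$ preserves a family of disjoint incompressible annuli, with boundary in $F\smallsetminus\gamma$, that cuts $V$ into pieces of three kinds:
\begin{enumerate}
\item solid tori and collars of tori of $P$, which meet $F$ in annuli and together contain $\gamma$;
\item $I$-bundles over surfaces of negative Euler characteristic, meeting $F$ in their horizontal boundary, with return map a bundle map;
\item pieces that have a finite-volume hyperbolic metric with geodesic boundary once the annuli and $P$ are deleted, with return map of finite order.
\end{enumerate}
By adding parallel annuli, we arrange that no two pieces of kinds (2) or (3) are adjacent.

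For a piece or union of pieces $X$, let $\widehat X$ be $X^\bullet$ with $2$-handles attached along its frontier annuli. For $Y=X\cap F$, let $\widehat Y$ be $Y$ capped off by disks. Suppose the translates of $X$ are disjoint or equal. Collapsing their frontier annuli to points shows that $\bigoplus_jH_1(h^j\widehat X)$ is a subquotient of $H_1(V^\bullet)$. Thus $H_1(\widehat X)$, and similarly $H_1(\widehat Y)$, has type K for the return map.

We first discard some trivial parts. Suppose that one of the annuli $A$ cuts off a submanifold $T$ with $T\cap F$ an annulus. The return map acts on the homology of the torus $A\cup(T\cap F)$ by $\pm1$. Otherwise the core of $A$ would be the only invariant slope, hence the rational longitude of $T^\bullet$. A dual curve would then span a copy of $\Z$ in $H_1(\widehat T)$ with return map $\pm1$, contrary to type K.

So deleting the maximal such $T$, which are disjoint, does not change $\phi$ up to isotopy and conjugacy. By Lemma \ref{cut} we still have a filling. We make this deletion, and call the annuli that have become part of $F$ \emph{dead}. A curve of $\gamma$ in a deleted part becomes the core of a dead annulus. If all these cores separate $F$, then $\Lambda(V)$ is unchanged.

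\begin{lemma}\label{source}
Some piece $X$ of kind (2) or (3) has $Y=X\cap F$ connected.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the dual graph of the remaining annuli in $V$, and $\mathcal H$ that of their boundaries in $F$. Subdivide each edge. The natural surjection $\mathcal H\to\mathcal G$ is two-to-one on edges. Both graphs have first homology of type K. So for each prime power $q$, their quotients $\mathcal H_q$ and $\mathcal G_q$ by $h^q$ are trees.

For $q$ a large power of $2$, the map $h^q$ has odd order on the graphs. Then $\mathcal H_q$ has twice as many edges as $\mathcal G_q$, so some vertex of $\mathcal G_q$ has a single preimage. It corresponds to a piece $X$ whose stabilizer permutes the components of $X\cap F$ transitively. Their number $k$ is odd.

Suppose that a prime $p$ divides $k$, and let $q$ be a large power of $p$. Then $\mathcal H_q$ has distinct vertices $y$ and $h^iy$ over the vertex $v$ given by $X$. Since $h$ has odd order on $\mathcal H_q$, it fixes a vertex. The path from $y$ to $h^iy$ runs towards that vertex and back. So $h^i$ takes its first edge to its last, and its interior avoids the orbit of $y$.

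The image of this path in $\mathcal G_q$ meets $v$ only at its ends. Its first and last edges therefore have the same image. So $h^i$ exchanges the two preimages of an edge, although it has odd order. This contradiction shows that $k=1$.

A piece of kind (1) with connected $Y$ would have been deleted.
\end{proof}

Let $A$ be the frontier of this piece $X$, and let $U$ be the union of its translates.

\begin{lemma}\label{model}
There is a nontrivial compression of $\phi$, supported in the translates of $Y$, to the map $h|_{F'}$ of Lemma \ref{cut}.
\end{lemma}

\begin{proof}
It suffices to extend the return map $\rho$ on $Y\cup A$ over a manifold with that boundary built from $A\times I$ by adding $0$- and $1$-handles. The resulting compression is nontrivial because $\chi(Y)<0$.

Suppose $X$ is of kind (2). If it had no dead annulus, $\widehat X$ would be an $I$-bundle over a closed nonorientable surface. Its homology would have torsion subgroup $\Z/2$, contrary to type K. So $X$ has a dead annulus, and $X$ itself has the required form.

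Suppose $X$ is of kind (3), and let $\rho$ have order $n$. Extend the action linearly over $\widehat X$. By type K, the orbifold groups of $\widehat X/\rho$ and $\widehat Y/\rho$ both have abelianization $\Z/n$. So $\widehat Y/\rho$ is a sphere, and loops about its cone points generate this abelianization. In particular, the underlying space of $\widehat X/\rho$ has trivial first homology.

The singular set of $\widehat X/\rho$ has no closed component. Indeed, linking number with one would give a nontrivial character vanishing on those loops. So the singular set consists of arcs, which pair cone points of equal order and inverse monodromy.

Consider the cocores of the $2$-handles. Their endpoints are the centers of the disks $\widehat Y\smallsetminus Y$. A cocore whose ends are not exchanged by its stabilizer projects to a singular arc, or to an arc joining two regular points. If its ends are exchanged, its stabilizer has order two. It then projects to a leg joining a regular point to a singular arc of order two.

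Reproduce this forest of arcs and legs in a ball bounded by $\widehat Y/\rho$, with each component planar in its own small ball cut off by a disk. The cover $\widehat Y\to\widehat Y/\rho$ extends to a cyclic cover of the ball, branched along the singular arcs.

We can arrange that the lifted cocores join the same pairs of points as in $\widehat X$. For singular arcs we have chosen the same pairs of cone points, and for legs the pairing is given by $\rho^{n/2}$. For an arc of either type, the lift starting at a given point can be made to end at any point of the other orbit, as follows. Push the endpoint around a loop of suitable monodromy, and carry the forest along; such a loop exists because $Y$ is connected. For two singular arcs, the pushes do not interfere, since the two ends of an arc have inverse monodromies and the orders of distinct singular arcs are coprime. Indeed, each prime divides the order of at most two cone points, as the abelianization is cyclic. Passing an end of one singular arc around an end of another therefore changes the pairing for each of them only in the primary components belonging to the other. Alternatively, and without changing any other pairing, one may use the following observation. A power of $\rho$ on the part of $F$ beyond one orbit of boundary circles is not available in general, so we record the precise statement needed.

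Let $a_1,\dots,a_k$ be the orders of the singular arcs, so that $\Z/n=\bigoplus\Z/a_i$. The pairing for arc $i$ is recorded by residues $\ell_{ij}\in\Z/a_j$ for $j\neq i$. One push of an end of arc $i$ around an end of arc $j$ changes $\ell_{ij}$ and $\ell_{ji}$ by units, and changes no other $\ell$. Since $a_i$ and $a_j$ are coprime, a suitable number of such pushes gives any prescribed pair $(\ell_{ij},\ell_{ji})$. We fix the singular arcs in this way first. We then fix the regular arcs, whose pushes affect no other pairing.

Delete invariant neighborhoods of the lifted cocores. The boundary of the result is equivariantly $Y\cup A$. The lifted disks cut it into balls and exteriors of trivial tangles, so it has the required form.
\end{proof}

\begin{proposition}\label{handle}
An automorphism with a filling extends over a handlebody.
\end{proposition}

\begin{proof}
Induct on the genus. If $F$ is compressible in $V$, use its characteristic compression body. Otherwise use Lemma \ref{model} with $\gamma=\varnothing$. In both cases $\phi$ compresses to a surface whose components have smaller genus, and their return maps have fillings by Lemma \ref{cut}.
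\end{proof}

We now return to knots. Consider an invariant essential multicurve in the fiber of a knot $K\subset S^3$. Each orbit of curves sweeps out a torus bounding a fibered knot exterior away from $K$. So each curve cuts off a subsurface with connected boundary, whose translates are disjoint or equal. We call such a subsurface, or the whole fiber, a \emph{branch}, and equip it with its return map.

A compression of a branch extends to the fiber. So Proposition \ref{handle} and (C1) give:
\begin{enumerate}
\item[(R)] If $K$ is minimal, no branch has a nontrivial compression all of whose closed interior boundary components have fillings.
\end{enumerate}

\begin{lemma}\label{two}
Let $F=\Sigma_1\cup_\gamma\Sigma_2$, where $\phi$ preserves each $\Sigma_i$ and restricts on it to a branch of a minimal knot. For any filling $V$ of $\phi$, the space $\Lambda(V)$ is the graph of an isomorphism $H_1(\Sigma_1;\Q)\to H_1(\Sigma_2;\Q)$.
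\end{lemma}

\begin{proof}
We induct on the genus. By symmetry, it suffices to show that $\Lambda(V)\cap H_1(\Sigma_1)=0$.

By (R) and Lemma \ref{cut}, each $\Sigma_i$ is incompressible. Take $X$ and $Y$ from Lemma \ref{source}. By (R) and Lemma \ref{model}, $Y$ lies in neither $\Sigma_i$. So $\gamma$ is the core of a dead annulus of $X$, and $Y=Y_1\cup_\gamma Y_2$ with $\chi(Y_i)<0$.

We claim that every frontier annulus of $X$ joins $Y_1$ to $Y_2$. If $X$ is of kind (2), then $X=Y_1\times I$ because $\gamma$ separates, and the claim holds.

Otherwise $Y_1$ sweeps out a Seifert submanifold of a knot exterior. This is a composing space, a cable space or a torus knot exterior \cite{JS}. Suppose that an annulus joins two boundary circles of $Y_1$. There are two cases.

In a composing space, $\rho$ is the identity on $Y_1$, and hence on $X$. Compress $Y_1$ along a curve enclosing the two circles. The closed surface that splits off is a component of $F'$, so it has a filling. This contradicts (R).

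In a $(p,q)$-cable space, $\rho$ has order $n=|pq|$. The inner circles form one orbit of length $p$, and there is a cone point of order $p$. The ends of the annulus are therefore exchanged. By the proof of Lemma \ref{model}, $|q|=1$ and there is a singular arc of order two. Since distinct singular arcs have coprime orders, $n=p=2$. Then $Y_1$ is a pair of pants, and $\Sigma_1$ capped off by a disk is equivariantly a component of $F'$. Compressing along $\gamma$ contradicts (R). This proves the claim.

Each component $V_e$ of $V'$ thus fills the union of a branch in $\Sigma_1$ and a branch in $\Sigma_2$. By induction, $\Lambda(V_e)$ is a graph. Since $\Lambda(V_e)\subset\Lambda(V)$, we have
\[
\Lambda(V)=\Lambda'\oplus\bigoplus_e\Lambda(V_e),\qquad\Lambda'\subset H_1(\widehat Y_1)\oplus H_1(\widehat Y_2).
\]
In kind (2), $\Lambda'$ is the graph given by the product structure. In kind (3), the characteristic polynomial of $\rho$ on $H_1(\widehat Y_1)$ is $1$ or the Alexander polynomial of a torus knot. It is a product of distinct cyclotomic polynomials, so there is no nonzero invariant isotropic subspace. In both cases $\Lambda'\cap H_1(\widehat Y_1)=0$.
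\end{proof}

\begin{proof}[Proof of Proposition \ref{matching}]
The closed fiber is $F=Y_0\cup F_1\cup\dots\cup F_r$. Here $F_i$ is the fiber of $K_i$, and $Y_0$ is a planar surface on which $\phi$ is the identity. By Proposition \ref{filling}, it suffices to prove the statement for $\Lambda(V)$, where $V$ is any filling. We induct on $r$.

The case $r=1$ is excluded by (R). For $r=2$, apply Lemma \ref{two}, Proposition \ref{handle} and (C3).

Let $r\geq3$. We will find $U$ as in Lemma \ref{cut}, with a nontrivial compression supported in $Y_0$. The components of $F'$ are then the closed fibers of proper subsums that partition the $K_i$. The Lagrangians of their fillings lie in $\Lambda(V)$, and they add up to it by dimension. The induction then finishes the proof.

Each $F_i$ is incompressible, by (R). If $Y_0$ is compressible, take $U$ to be its characteristic compression body. Otherwise put $\gamma=\partial Y_0$, and take $X$ and $Y$ from Lemma \ref{source}. By (R) and Lemma \ref{model}, $Y$ lies in no $F_i$.

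Suppose that $Y$ contains some $\partial F_i$, necessarily as the core of a dead annulus. On the side of that annulus in $Y_0$, the map $h$ is isotopic to the identity on a subsurface of negative Euler characteristic. Since $h|_X$ is periodic or a bundle map, it is isotopic to the identity. So the piece of the torus decomposition adjacent to $K_i$ is Seifert fibered with meridional fibers. Then $K_i$ is composite, a contradiction.

Hence $Y\subset Y_0$, and Lemma \ref{model} provides the compression.
\end{proof}

\end{document}
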